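\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\act}{\mathrm{act}}
\newcommand{\bs}{\mathbf{s}}

\begin{document}

\title[Tutte polynomials of convergent graph sequences]{Tutte polynomials and acyclic orientations of Benjamini--Schramm convergent graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 05C31. Secondary: 05C30, 82B20}
\keywords{Tutte polynomial, acyclic orientations, chromatic polynomial, graph limits}

\begin{abstract}
Let $(G_n)_n$ be any Benjamini--Schramm convergent sequence of graphs of bounded average degree, and let $T_G$ be the Tutte polynomial of $G$. We prove that
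$$\lim_{n\to\infty}T_{G_n}(x,y)^{1/v(G_n)}$$
exists for all $x\geq 1$ and $0\leq y\leq 1$. The condition $x\geq 1$ cannot be weakened. In particular, the exponential growth rate of the number of acyclic orientations is determined by the local limit, and so is that of the chromatic polynomial at every negative number.

The theorem contains the convergence result of Lyons for spanning trees, and it removes the assumptions of regularity and large girth from that of Bencs and Csikv\'ari. The proof rests on the fact, also proved here, that the antiferromagnetic Potts partition function with a negative number of colors is log-concave in its coupling constants.
\end{abstract}

\maketitle

\section{Introduction}

We write $v(G)$, $e(G)$ and $k(G)$ for the numbers of vertices, edges and connected components of a graph $G=(V,E)$, and $k(A)$ for the number of components of $(V,A)$. The Tutte polynomial \cite{Tutte}
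$$T_G(x,y)=\sum_{A\subseteq E}(x-1)^{k(A)-k(G)}(y-1)^{k(A)+|A|-v(G)}$$
has non-negative coefficients. Among its values are the number $\tau(G)=T_G(1,1)$ of spanning trees of a connected graph, the number $T_G(2,1)$ of forests, and the number $a(G)=T_G(2,0)$ of acyclic orientations \cite{Stanley}. The line $y=0$ carries the chromatic polynomial: for $z<0$ we have
\begin{equation}\label{eq:chrom}
|\ch(G,z)|=|z|^{k(G)}T_G(1-z,0).
\end{equation}

We ask whether the exponential order of these numbers can be read off from the local structure of the graph. A sequence $(G_n)_n$ of finite simple graphs is \emph{Benjamini--Schramm convergent} \cite{BS} if, for every $r$, the isomorphism type of the ball of radius $r$ around a uniformly random vertex of $G_n$ converges in distribution. The model for our result is the following theorem.

\begin{Th}[Lyons \cite{Lyons}]\label{th:Lyons}
If $(G_n)_n$ is a Benjamini--Schramm convergent sequence of connected graphs of bounded average degree, then $\tau(G_n)^{1/v(G_n)}$ converges.
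\end{Th}

Ab\'ert and Hubai \cite{AH} asked at which other points the Tutte polynomial has this property. Bencs and Csikv\'ari treated a whole half-strip for the sequences that converge to a regular tree.

\begin{Th}[Bencs and Csikv\'ari \cite{BC}]\label{th:BC}
Let $d\geq 3$, and let $(G_n)_n$ be $d$-regular graphs whose girth tends to infinity. For $x\geq 1$ and $0\leq y\leq 1$ the sequence $T_{G_n}(x,y)^{1/v(G_n)}$ tends to
$$(d-1)\left(\frac{(d-1)^2}{(d-1)^2-x}\right)^{d/2-1}\ \text{ if } x\leq d-1,\quad\text{and to}\quad x\left(\frac{x}{x-1}\right)^{d/2-1}\ \text{ if } x>d-1.$$
\end{Th}

We prove convergence on the same half-strip in the full generality of Theorem~\ref{th:Lyons}.

\begin{Th}\label{th:main}
Let $(G_n)_n$ be a Benjamini--Schramm convergent sequence of graphs of bounded average degree. Then the limit
$$\lim_{n\to\infty}T_{G_n}(x,y)^{1/v(G_n)}$$
exists for every $x\geq 1$ and $0\leq y\leq 1$. It is a continuous function of $(x,y)$, and it depends only on the Benjamini--Schramm limit of the sequence.
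\end{Th}

The range of $x$ is best possible. The path and the cycle on $n$ vertices have the same limit, and their Tutte polynomials are $x^{n-1}$ and $y+x+\dots+x^{n-1}$. If $0\leq x<1$, $y\geq 0$ and $(x,y)\neq(0,0)$, then the $n$th roots of these numbers tend to $x$ and to $1$, respectively. So Theorem~\ref{th:main} finds all non-trivial points of the band $x\geq 0$, $0\leq y\leq 1$ at which every such sequence has a limit. Its substance is the range $y<1$, where the subgraph expansion has terms of both signs; the line $y=1$ is obtained by continuity. We do not treat $y>1$.

The ratio $k(G)/v(G)$ is the average over the vertices of the reciprocal of the size of their component, so it converges along every convergent sequence. By \eqref{eq:chrom}, the case $y=0$ therefore reads as follows.

\begin{Th}\label{th:acyclic}
Let $(G_n)_n$ be a Benjamini--Schramm convergent sequence of graphs of bounded average degree. Then $a(G_n)^{1/v(G_n)}$ converges. More generally, $|\ch(G_n,z)|^{1/v(G_n)}$ converges for every real $z<0$.
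\end{Th}

By a theorem of Elek \cite{Elek}, this means that for graphs of bounded degree $\frac{1}{v(G)}\ln a(G)$ can be estimated to any given precision by sampling a bounded number of balls of bounded radius.

The main new ingredient is an inequality that holds for all graphs.

\begin{Th}\label{th:potts}
For every graph $G=(V,E)$ and every $q<0$, the function
$$\bs\mapsto \ln\Big|\sum_{A\subseteq E}q^{k(A)}\prod_{e\in A}\big(\exp(-s_e)-1\big)\Big|$$
is concave on $[0,\infty)^E$.
\end{Th}

For a positive integer $q$ the sum is the partition function of the antiferromagnetic Potts model with couplings $s_e$, and its logarithm is convex. Theorem~\ref{th:potts} says that the inequality reverses when $q$ is negative.
\bigskip

\textbf{Related works.} For general convergent sequences of maximum degree $\Delta$, the published results with $y<1$ that we know of concern parameters that are large in terms of $\Delta$. Borgs, Chayes, Kahn and Lov\'asz \cite{BCKL} proved the convergence of $\ch(G_n,q)^{1/v(G_n)}$ for integers $q>2\Delta$. Ab\'ert and Hubai \cite{AH} extended this to the complement of a disk containing all chromatic roots. Such a disk was found by Sokal \cite{Sokal}, and by Bencs and Regts \cite{BR} its radius can be taken to be $4.25\Delta$. Csikv\'ari and Frenkel \cite{CF} proved the analogous result for the Tutte polynomial. These arguments do not reach the point $z=-1$ that counts acyclic orientations. Moreover, no zero-free neighborhood can cover the whole half-strip, since the limit in Theorem~\ref{th:BC} is not analytic at $x=d-1$.

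Inside the disk, the limit of $a(G_n)^{1/v(G_n)}$ was computed for cubic graphs of large girth by Borb\'enyi, Csikv\'ari and Luo \cite{BCL}, and for all degrees in \cite{BC}. Bencs, Borb\'enyi and Csikv\'ari \cite{BBC} handled further points with $y>1$ for regular graphs of large girth. They also proved that the number of Eulerian orientations has a growth rate along convergent sequences of Eulerian graphs of bounded degree \cite{BBC2}.

The sum in Theorem~\ref{th:potts} has constant sign, see Jackson and Sokal \cite{JS}. Br\"and\'en and Huh \cite{BH} proved that the Potts partition function is log-concave in the edge weights when $0<q\leq 1$ and the weights are positive. Log-concavity properties of the coefficients of the Tutte polynomial are proved in \cite{BEST}. Our proof of Theorem~\ref{th:potts} is elementary. It uses a matrix differential equation in the spirit of the trickle-down method \cite{Opp,AKV}.

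The strategy for Theorem~\ref{th:main} is the following. We write $T_G(x,y)$ as a positive sum over partitions of the vertex set. We then perturb the weights slightly, in the way an external field is added to random forests in \cite{BCHS}, and show that the blocks of a random partition become small. Concavity allows us to compare any distribution on partitions with the correct one, losing only a constant factor in relative entropy while we delete and contract edges until the graph falls into small pieces. This step adapts ideas from entropic independence \cite{AJKPV} and from the entropy factorization of Chen, Liu and Vigoda \cite{CLV}. It follows that a local Markov chain, run for a bounded time, is already close to equilibrium.
\bigskip

\noindent\textbf{Organization of this paper.} Section~\ref{sec:Z} introduces the perturbed partition function $Z_H$. Section~\ref{sec:concave} proves that it is log-concave, which includes Theorem~\ref{th:potts}. In Section~\ref{sec:blocks} we bound the sizes of the blocks, and in Section~\ref{sec:entropy} we pass from local to global equilibrium. Section~\ref{sec:bounded} proves Theorem~\ref{th:main} for bounded degrees in the interior of the half-strip, and Section~\ref{sec:general} removes these two restrictions.

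\section{The partition function $Z_H$}\label{sec:Z}

Since we will contract edges, we work with multigraphs $H$ in which every vertex $v$ has a positive integer \emph{mass} $m_v$. Loops are allowed. Contracting a non-loop edge adds up the masses of its ends. In an ordinary graph all masses are $1$. We write $m(S)=\sum_{v\in S}m_v$.

Fix $\lambda>0$ and $h\geq 0$. Each edge has a parameter $s_e\geq 0$, and we put $y_e=\exp(-s_e)$.

\begin{Def}
Let
$$c_H=(-1)^{v(H)-1}\sum_{A\subseteq E(H):\ k(A)=1}\ \prod_{e\in A}(y_e-1).$$
For a partition $\pi$ of $V(H)$ let
$$W_H(\pi)=\prod_{S\in\pi}\big(\lambda+h\,m(S)\big)\,c_{H[S]},\qquad\text{and let}\qquad Z_H=\sum_\pi W_H(\pi).$$
\end{Def}

If $h=0$, then grouping the edge sets by their components gives
$$Z_H=(-1)^{v(H)}\sum_{A\subseteq E(H)}(-\lambda)^{k(A)}\prod_{e\in A}(y_e-1).$$
In particular,
\begin{equation}\label{eq:ZT}
Z_G=(x-1)^{k(G)}(1-y)^{v(G)}T_G(x,y)\quad\text{if } h=0,\ y_e\equiv y,\ \lambda=(x-1)(1-y).
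\end{equation}

Fix an order of the edges. Given a spanning forest $F$, an edge $g\notin F$ is \emph{active} if its ends are joined in $F$ by a path all of whose edges precede $g$. Loops are always active. The next lemma is Tutte's expansion in our notation.

\begin{Lemma}\label{lem:rec}
(a) If $e$ is a loop, then $W_H(\pi)=y_eW_{H-e}(\pi)$. Otherwise
$$W_H(\pi)=W_{H-e}(\pi)+(1-y_e)W_{H/e}(\pi),$$
where $W_{H/e}(\pi)=0$ if $\pi$ separates the ends of $e$. The same recursions hold for $Z_H$.

\noindent (b) We have
$$W_H(\pi)=\prod_{S\in\pi}\big(\lambda+h\,m(S)\big)\sum_F\ \prod_{e\in F}(1-y_e)\prod_{g\ \mathrm{active}}y_g,$$
where $F$ runs over the spanning forests whose components are the blocks of $\pi$.
\end{Lemma}

\begin{proof}
For (a), split the sum defining $c_{H[S]}$ according to whether $e\in A$. Part (b) follows by induction on the number of edges if we apply (a) to the first edge.
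\end{proof}

Thus $W_H(\pi)\geq 0$ and $Z_H>0$, and $Z_H$ is non-decreasing in the masses.

\begin{Lemma}\label{lem:edge}
If $e$ is not a loop, then $Z_{H/e}\leq Z_{H-e}/\lambda$. Consequently, for every edge $e$,
$$y_eZ_{H-e}\leq Z_H\leq(1+1/\lambda)Z_{H-e}.$$
\end{Lemma}

\begin{proof}
The forests of $H/e$ are those forests of $H-e$ in which the ends of $e$ lie in different trees. An edge that is active in $H-e$ is active in $H/e$ as well. If the two trees have masses $m$ and $m'$, then $\lambda+h(m+m')\leq(\lambda+hm)(\lambda+hm')/\lambda$. So the first inequality holds term by term. The others follow from Lemma~\ref{lem:rec}(a).
\end{proof}

\section{Concavity}\label{sec:concave}

Here we prove that $Z_H$ is log-concave, and we turn this into an entropy inequality. Theorem~\ref{th:potts} is the case $h=0$, $\lambda=-q$ of the following statement. We write $B\preceq 0$ if the symmetric matrix $B$ is negative semidefinite.

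\begin{Th}\label{th:concave}
The function $\bs\mapsto\ln Z_H$ is concave on $[0,\infty)^{E(H)}$.
\end{Th}

\begin{proof}
Let $f=\ln Z_H$. We show by induction on $v(H)$ that $\nabla^2f\preceq 0$ everywhere on $[0,\infty)^{E(H)}$. A loop $e$ only adds the linear term $-s_e$ to $f$. This settles the case $v(H)=1$, and it allows us to assume that $H$ has no loops.

Let $H_e$ be obtained from $H$ by identifying the ends of $e$ and keeping $e$ as a loop, and let $f_e=\ln Z_{H_e}$. By induction $\nabla^2f_e\preceq 0$. Write $\partial_e=\partial/\partial s_e$. Lemma~\ref{lem:rec} gives $\partial_eZ_H=y_eZ_{H/e}=Z_{H_e}$, and so
$$\rho_e:=\partial_ef=\exp(f_e-f)>0.$$

First we consider the point $\bs=0$. Put $h_v=hm_v$ and $\alpha_v=\lambda+h_v$. At this point $Z_H=\prod_v\alpha_v$, and for an edge $e$ with ends $u,v$ the number $\rho_e$ equals
$$\rho_{uv}=\frac{\lambda+h_u+h_v}{\alpha_u\alpha_v}.$$
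If $g$ is equal or parallel to $e$, then $g$ is a loop of $H_e$, whence $\partial_e\partial_gf=-\rho_{uv}-\rho_{uv}^2$. If $g$ has ends $u,w$ with $w\neq v$, then
$$\partial_e\partial_gf=\frac{\lambda+h_u+h_v+h_w}{\alpha_u\alpha_v\alpha_w}-\rho_{uv}\rho_{uw}=-\frac{h_vh_w}{\alpha_u^2\alpha_v\alpha_w}.$$
If $e$ and $g$ have no common end, then $\partial_e\partial_gf=0$. For $\xi\in\mathbb{R}^{E(H)}$ let $\xi_{uv}$ be the sum of $\xi_e$ over the edges joining $u$ and $v$. Then $\xi^T\nabla^2f(0)\,\xi$ equals
$$-\sum_u\frac{1}{\alpha_u^2}\Big(\sum_{v\neq u}\frac{h_v}{\alpha_v}\xi_{uv}\Big)^2-\sum_{\{u,v\}}\Big(\rho_{uv}+\rho_{uv}^2-\frac{h_u^2+h_v^2}{\alpha_u^2\alpha_v^2}\Big)\xi_{uv}^2.$$
This is at most $0$, because $(\lambda+h_u+h_v)^2\geq h_u^2+h_v^2$.

Now fix $\bs$, and let $B(t)$ be the Hessian of $f$ at the point $t\bs$, where $0\leq t\leq 1$. We have
$$\nabla^2\rho_e=\rho_e(\nabla^2f_e-\nabla^2f)+\rho_e^{-1}(\nabla\rho_e)(\nabla\rho_e)^T,$$
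and $\nabla\rho_e$ is the column of $\nabla^2 f$ indexed by $e$. Therefore
$$B'=\sum_es_e\nabla^2\rho_e=N-\sigma B+BRB,$$
where $N=\sum_es_e\rho_e\nabla^2f_e\preceq 0$, $\sigma=\sum_es_e\rho_e$ and $R=\mathrm{diag}(s_e/\rho_e)$, with $\rho_e$ and $\nabla^2f_e$ evaluated at $t\bs$. With $P=\frac12(BR-\sigma\,\mathrm{Id})$ this reads $B'=N+PB+BP^T$. Let $U(t)$ solve the linear equation $U'=-UP$, $U(0)=\mathrm{Id}$. Then $U(t)$ is invertible, and
$$(UBU^T)'=UNU^T\preceq 0.$$
Since $B(0)\preceq 0$, we get $B(1)\preceq 0$.
\end{proof}

\subsection{An entropy inequality}

From now on we fix $s>0$ and give every edge the parameter $s$. We put $y=\exp(-s)$ and $\theta=y/(1-y)$. Let
$$\mu_H(\pi)=W_H(\pi)/Z_H.$$
This is a probability distribution, and its support consists of the partitions with connected blocks. For a non-loop edge $e$ and $\pi$ in the support let
$$X_e(\pi)=\frac{(1-y)W_{H/e}(\pi)}{W_H(\pi)}\in[0,1],\qquad p_e=\E_{\mu_H}X_e=\frac{(1-y)Z_{H/e}}{Z_H}.$$
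By Lemma~\ref{lem:rec},
\begin{equation}\label{eq:grad}
\partial_e\ln W_H(\pi)=\theta X_e(\pi),\qquad \partial_e\ln Z_H=\theta p_e.
\end{equation}

Let $D(\nu\|\mu)=\sum_\omega\nu(\omega)\ln\frac{\nu(\omega)}{\mu(\omega)}$ be the relative entropy. We use its standard properties, see \cite[Chapter 4]{BLM}: convexity, the chain rule, the data processing inequality, Pinsker's inequality $\nu(A)\leq\mu(A)+\sqrt{D(\nu\|\mu)/2}$, and the inequality
\begin{equation}\label{eq:var}
\ln\E_\mu\exp(\phi)\geq\E_\nu\phi-D(\nu\|\mu).
\end{equation}
We also use that for a product measure $\mu=\mu_1\times\dots\times\mu_r$,
\begin{equation}\label{eq:tensor}
D(\nu\|\mu)\leq\sum_{i=1}^r\E_\nu D\big(\nu(\omega_i\in\cdot\mid\omega_j,\ j\neq i)\,\|\,\mu_i\big).
\end{equation}

\begin{Lemma}\label{lem:transport}
For every $H$ and every probability distribution $\nu$ on the support of $\mu_H$,
$$\sum_{e\ \text{not a loop}}(\E_\nu X_e-p_e)^2\leq\frac{8}{\theta^2s^2}\,D(\nu\|\mu_H).$$
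\end{Lemma}

\begin{proof}
Let $\bs$ be the vector with all entries $s$. Let $\xi$ be a vector that vanishes on the loops and satisfies $|\xi_e|\leq s/2$. For $t\geq s/2$ the second derivative of $\ln(1-\exp(-t))$ is $-(2\sinh(t/2))^{-2}\geq-4/s^2$. So each term in Lemma~\ref{lem:rec}(b), evaluated at $\bs+\xi$ and multiplied by $\exp(2\|\xi\|_2^2/s^2)$, is a log-convex function of $\xi$. Sums of log-convex functions are log-convex, and hence \eqref{eq:grad} gives
$$\ln\frac{W_H(\pi;\bs+\xi)}{W_H(\pi;\bs)}\geq\theta\sum_e\xi_eX_e(\pi)-\frac{2}{s^2}\|\xi\|_2^2.$$
By Theorem~\ref{th:concave} and \eqref{eq:var},
$$\theta\sum_e\xi_ep_e\geq\ln\frac{Z_H(\bs+\xi)}{Z_H(\bs)}\geq\theta\sum_e\xi_e\E_\nu X_e-\frac{2}{s^2}\|\xi\|_2^2-D(\nu\|\mu_H).$$
Choose $\xi_e=\frac14\theta s^2(\E_\nu X_e-p_e)$ on the non-loop edges. This is allowed because $\theta s\leq 1$, and it gives the claim.
\end{proof}

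\section{The sizes of the blocks}\label{sec:blocks}

This section is where the perturbation is needed. Until the end of the proof of Theorem~\ref{th:bounded} we assume that $h>0$ and that $G$ is a simple graph of maximum degree at most $\Delta$, where $\Delta\geq 1$. All constants, including $C,C_1,C_2$, may depend on $\Delta,\lambda,h,s$, but on nothing else.

For a positive integer $K$ let $\mu_G^K$ be $\mu_G$ conditioned on the event that all blocks have at most $K$ vertices. Let $S_v$ be the block containing $v$. The product form of $W_G$ gives a \emph{Markov property}: given that certain sets are blocks, the partition of the remaining set $U$ has law $\mu^K_{G[U]}$.

\begin{Lemma}\label{lem:moments}
Let $M_j$ be the supremum of $\E_{\mu_G^K}|S_v|^j$ over all $G$, $K$ and $v$. Then $M_j<\infty$ for every integer $j\geq 0$.
\end{Lemma}

\begin{proof}
Choose a spanning forest $F$ with trees of size at most $K$, together with a root in each tree, with probability proportional to
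$$(1-y)^{|F|}\,y^{\act(F)}\prod_S\Big(h+\frac{\lambda}{|S|}\Big).$$
Here $\act(F)$ is the number of active edges, and $S$ runs over the vertex sets of the trees. By Lemma~\ref{lem:rec}(b), these sets form a partition with law $\mu_G^K$. Given $F$, the roots are independent and uniform in their trees.

To \emph{cut} at a non-root vertex $w$ means to remove the edge from $w$ to its parent and to make $w$ a root. Cutting creates no active edge. It increases the factor of the old tree, and it adds a new factor that is at least $h$. So it multiplies the probability by at least $h$.

Let $\Gamma$ be the path from $v$ to its root, and let $|\Gamma|$ be its number of vertices. If $|\Gamma|>i\geq 1$, then cutting at the $i$th vertex of $\Gamma$ gives a forest with $|\Gamma|=i$. Each forest arises in this way at most $\Delta$ times. Hence $\PP(|\Gamma|>i)\leq\frac{\Delta}{h}\PP(|\Gamma|=i)$, and by induction
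\begin{equation}\label{eq:depth}
\PP(|\Gamma|>i)\leq\Big(\frac{\Delta}{\Delta+h}\Big)^i.
\end{equation}

Now condition on $\Gamma$, and let $uw$ be an edge with $u\in\Gamma$ and $w\notin\Gamma$. If $u$ is the parent of $w$, let $N_{uw}$ be the number of descendants of $w$, including $w$. Otherwise let $N_{uw}=0$. On the forests with $N_{uw}=i\geq 1$, cutting at $w$ is injective and does not change $\Gamma$. Therefore
\begin{align*}
\PP(N_{uw}=i\mid\Gamma)&\leq\frac1h\,\PP\big(w\notin S_v,\ |S_w|=i,\ w\text{ is a root}\mid\Gamma\big)\\
&=\frac{1}{hi}\,\PP\big(w\notin S_v,\ |S_w|=i\mid\Gamma\big).
\end{align*}
Given the rooted tree containing $v$, the other blocks have law $\mu^K_{G-S_v}$. Multiplying by $i^{j+1}$ and summing over $i$, we get $\E(N_{uw}^{j+1}\mid\Gamma)\leq M_j/h$.

Finally, $|S_v|=\sum_{u\in\Gamma}1+\sum_{uw}N_{uw}$ is a sum of at most $(\Delta+1)|\Gamma|$ terms. By the power mean inequality,
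$$\E\big(|S_v|^{j+1}\mid\Gamma\big)\leq(\Delta+1)^j\,|\Gamma|^{j+1}\Big(1+\frac{\Delta M_j}{h}\Big).$$
Since $M_0=1$, the lemma follows from \eqref{eq:depth} by induction on $j$.
\end{proof}

We now fix two constants,
$$L=4\Delta M_2\qquad\text{and}\qquad t_0=\ln(4\Delta L).$$

\begin{Def}\label{def:Q}
Let $\pi$ be a random partition of $V(G)$ with connected blocks. Let $E_0$ contain each edge of $G$ with probability $\exp(-t_0)$, independently of the other edges and of $\pi$. Let $Q^*(v)$ be the smallest union of blocks that contains $v$ and has the following property: if $uw$ is an edge with $u\in Q^*(v)$, and $uw\in E_0$ or $|S_w|>L$, then $w\in Q^*(v)$.
\end{Def}

\begin{Lemma}\label{lem:subcritical}
If $\pi$ has law $\mu_G^K$, then $\E|Q^*(v)|\leq 2M_1$.
\end{Lemma}

\begin{proof}
Start with $Q=S_v$. As long as there is an unexamined edge $uw$ with $u\in Q$ and $w\notin Q$, examine one: look at $S_w$ and at whether $uw\in E_0$, and add $S_w$ to $Q$ if $uw\in E_0$ or $|S_w|>L$. The final set is $Q^*(v)$, and the number of examined edges is at most $\Delta|Q^*(v)|$.

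Consider one step, conditionally on the past. Blocks of size at most $L$ contribute at most $L\exp(-t_0)$ to the expected growth of $Q$. A block of size greater than $L$ cannot have been seen before, as it would already be in $Q$. By the Markov property, such blocks contribute at most $M_2/L$. The sum of the two bounds is $1/(2\Delta)$. Hence $\E|Q^*(v)|\leq M_1+\frac12\E|Q^*(v)|$.
\end{proof}

\section{From local to global equilibrium}\label{sec:entropy}

We now show that a distribution which looks like $\mu_G^K$ inside most balls is close to $\mu_G$. Let $n=v(G)$, and let $\Lambda_v$ be the ball of radius $2K$ around $v$. Let $\pi^v$ be the collection of those blocks of $\pi$ that are not contained in $\Lambda_v$. For a distribution $\nu$ on the support of $\mu_G^K$ put
$$I_v(\nu)=\E_\nu D\big(\nu(\cdot\mid\pi^v)\,\|\,\mu_G^K(\cdot\mid\pi^v)\big),\qquad I(\nu)=\sum_vI_v(\nu).$$

\begin{Th}\label{th:localglobal}
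For all $G$, $K$ and $\nu$ as above,
$$D(\nu\|\mu_G)\leq C\Big(\frac nK+I(\nu)+\sqrt{nI(\nu)}\Big).$$
\end{Th}

It is essential that $C$ does not depend on $K$. The theorem is the combination of Lemmas~\ref{lem:flow} and~\ref{lem:end} below.

\subsection{A random deletion--contraction process}

By a \emph{minor} we mean a multigraph $H$ obtained from $G$ by deleting edges and contracting non-loop edges. Its vertices are disjoint connected subsets of $V(G)$, and the mass of a vertex is its size. We regard partitions of $V(H)$ as partitions of $V(G)$. An edge of $H$ is \emph{available} if it is not a loop and at least one of its ends has mass at most $L$.

\begin{Lemma}\label{lem:marginal}
There is a constant $\kappa>0$ such that $\kappa\leq p_e\leq 1-\kappa$ for every available edge $e$ of every minor $H$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:edge}, $1-p_e=Z_{H-e}/Z_H\geq\lambda/(1+\lambda)$. Let $u$ be an end of $e$ of mass at most $L$. It is incident with at most $\Delta L$ edges. Deleting them one by one and using Lemma~\ref{lem:edge}, we get
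$$Z_H\leq(1+1/\lambda)^{\Delta L}(\lambda+hL)Z_{H-u}.$$
If we delete the same edges from $H/e$, then we obtain $H-u$ with one mass increased. So $Z_{H/e}\geq y^{\Delta L}Z_{H-u}$. These two inequalities bound $p_e=(1-y)Z_{H/e}/Z_H$ from below.
\end{proof}

Draw $\pi$ from $\nu$, and give each edge of $G$ an independent Poisson clock of rate $1$. We define minors $(H_t)_{t\geq 0}$ with $H_0=G$ as follows. When the clock of an available edge $e$ of the current minor $H$ rings, we pass to $H/e$ or to $H-e$, with respective probabilities
$$X_e(\pi)=\frac{(1-y)W_{H/e}(\pi)}{W_H(\pi)}\qquad\text{and}\qquad 1-X_e(\pi)=\frac{W_{H-e}(\pi)}{W_H(\pi)}.$$
All other rings are ignored. Note that $W_{H_t}(\pi)>0$ at all times, so every vertex of $H_t$ lies inside a block of $\pi$.

These probabilities telescope, and availability depends only on $H$. Hence the likelihood of a history ending in $H$ is $W_H(\pi)/W_G(\pi)$ times a factor that does not depend on $\pi$. Given such a history, the law of $\pi$ is therefore
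\begin{equation}\label{eq:posterior}
\nu_H(\pi)\ \propto\ \nu(\pi)\,\frac{W_H(\pi)}{W_G(\pi)}.
\end{equation}
If $\pi$ were drawn from $\mu_G$, this law would be $\mu_H$. Let $\Phi(H)=D(\nu_H\|\mu_H)$.

\begin{Lemma}\label{lem:flow}
We have $D(\nu\|\mu_G)\leq C\,\E\Phi(H_{t_0})$.
\end{Lemma}

\begin{proof}
By \eqref{eq:posterior}, $(H_t)$ is a Markov chain. In state $H$, an available edge $e$ is contracted at rate $\hat p_e=\E_{\nu_H}X_e$ and deleted at rate $1-\hat p_e$. Apply the chain rule to the pair consisting of $\pi$ and the fate of $e$. This gives
$$\Phi(H)=d_e+\hat p_e\Phi(H/e)+(1-\hat p_e)\Phi(H-e),$$
where $d_e$ is the relative entropy between the Bernoulli distributions with means $\hat p_e$ and $p_e$. By $\ln z\leq z-1$ and Lemma~\ref{lem:marginal},
$$d_e\leq\frac{(\hat p_e-p_e)^2}{p_e(1-p_e)}\leq\frac{(\hat p_e-p_e)^2}{\kappa^2}.$$
By Lemma~\ref{lem:transport}, the sum of $d_e$ over the available edges is at most $C_1\Phi(H)$, where $C_1=8/(\theta s\kappa)^2$. Hence $\frac{d}{dt}\E\Phi(H_t)\geq-C_1\E\Phi(H_t)$, and the lemma holds with $C=\exp(C_1t_0)$.
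\end{proof}

\subsection{The minor at time $t_0$}

We will need a crude bound. Let $H$ be a minor of an induced subgraph of $G$, with total mass $m$. It has at most $\Delta m$ edges. By Lemma~\ref{lem:rec}(b), $Z_H\leq 2^{\Delta m}(1+\lambda+h)^m$, and every non-zero $W_H(\pi)$ is at least $\min(1,\lambda)^m\min(y,1-y)^{\Delta m}$. So
\begin{equation}\label{eq:crude}
\mu_H(\pi)\geq\exp(-C_2m)\quad\text{for every $\pi$ in the support of $\mu_H$.}
\end{equation}

\begin{Lemma}\label{lem:end}
We have $\E\Phi(H_{t_0})\leq I(\nu)+C\big(n/K+\sqrt{nI(\nu)}\big)$.
\end{Lemma}

\begin{proof}
Write $H=H_{t_0}$. We regard the components of $H$ as subsets of $V(G)$, and we let $Q(v)$ be the one containing $v$. Each component is connected in $G$, and it is a union of blocks of $\pi$. The measure $\mu_H$ is the product of the measures $\mu_{H[Q]}$ over the components $Q$. So by \eqref{eq:tensor} we have $\Phi(H)\leq\sum_Q\Phi_Q$, where
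$$\Phi_Q=\E_{\nu_H}D\big(\nu_H(\pi|_Q\in\cdot\mid\pi|_{V(G)\setminus Q})\,\|\,\mu_{H[Q]}\big).$$
We treat the small and the large components separately.
\medskip

\emph{Components with at most $K$ vertices.} Fix $v$. Let $Y_v$ be the pair $(H,\pi|_{V(G)\setminus Q(v)})$ if $|Q(v)|\leq K$, and let it be the pair $(H,\pi)$ otherwise. In the first case $Q(v)\subseteq\Lambda_v$. So in both cases $\pi^v$ is a function of $Y_v$. The conditional law of $Y_v$ given $\pi$ is the same whether $\pi$ is drawn from $\nu$ or from $\mu_G^K$. The chain rule and the data processing inequality thus give
$$\E\,D\big(\nu(\cdot\mid Y_v)\,\|\,\mu_G^K(\cdot\mid Y_v)\big)\leq I_v(\nu).$$
If $|Q(v)|\leq K$, then the restriction on the block sizes is void inside $Q(v)$. By \eqref{eq:posterior}, the law of $\pi|_{Q(v)}$ under $\mu_G^K(\cdot\mid Y_v)$ is then $\mu_{H[Q(v)]}$. Hence the left side equals $\E\big(\Phi_{Q(v)}\mathbf{1}_{|Q(v)|\leq K}\big)$. Summing over $v$, we see that the small components contribute at most $I(\nu)$.
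\medskip

\emph{Components with more than $K$ vertices.} By \eqref{eq:crude} we have $\Phi_Q\leq C_2|Q|$. So these components contribute at most $C_2\sum_v\PP(|Q(v)|>K)$.

Let $E_0$ be the set of edges whose clock did not ring by time $t_0$. It is distributed as in Definition~\ref{def:Q}. The contracted edges and the loops of $H$ lie inside blocks of $\pi$. Any other edge of $H$ either belongs to $E_0$, or was unavailable when its clock rang, in which case both of its ends lie in blocks of size greater than $L$. Therefore $Q(v)\subseteq Q^*(v)$.

Suppose for a moment that $\pi$ has law $\mu_G^K$, and condition on $\pi^v$. The rest of $\pi$ has law $\mu^K_{G[U]}$, where $U$ is the set not covered by $\pi^v$. Since blocks are connected and have at most $K$ vertices, $U$ contains the ball of radius $K$ around $v$. If the set $Q^*(v)$ formed in $G[U]$ has at most $K$ vertices, then all its neighbors lie in $U$, so it coincides with the set $Q^*(v)$ formed in $G$. By Lemma~\ref{lem:subcritical}, the conditional probability of $|Q^*(v)|>K$ is thus at most $2M_1/K$, whatever $\pi^v$ is.

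Now let $\pi$ have law $\nu$ again. Pinsker's inequality for the conditional laws and Jensen's inequality give
$$\PP(|Q(v)|>K)\leq\PP(|Q^*(v)|>K)\leq\frac{2M_1}{K}+\sqrt{I_v(\nu)/2}.$$
We finish by summing over $v$ and using the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem~\ref{th:main} for bounded degrees, $x>1$ and $0<y<1$}\label{sec:bounded}

It remains to produce, by a local rule, a distribution to which Theorem~\ref{th:localglobal} applies. We use heat-bath dynamics and the classical observation that its free energy decreases until the local equilibrium equations hold \cite{Holley}.

Start from the partition into singletons, and give each vertex of $G$ an independent Poisson clock of rate $1$. When the clock of $v$ rings, resample the partition from $\mu_G^K(\cdot\mid\pi^v)$. Let $\nu_t$ be the law of the partition at time $t$, and let $\nu_G^K=\nu_{K^2}$.

\begin{Lemma}\label{lem:mix}
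We have $D(\nu_G^K\|\mu_G)\leq Cn/K$.
\end{Lemma}

\begin{proof}
Let $P_v$ be the transition matrix of an update at $v$. Then $\frac{d}{dt}\nu_t=\sum_v(\nu_tP_v-\nu_t)$, and by the chain rule $D(\nu P_v\|\mu_G^K)=D(\nu\|\mu_G^K)-I_v(\nu)$. By convexity, for $t>0$ we get
$$\frac{d}{dt}D(\nu_t\|\mu_G^K)\leq-I(\nu_t).$$
By \eqref{eq:crude}, $D(\nu_0\|\mu_G^K)\leq C_2n$. So there is a time $t\leq K^2$ with $I(\nu_t)\leq C_2n/K^2$. At this time $D(\nu_t\|\mu_G)\leq Cn/K$ by Theorem~\ref{th:localglobal}. The difference $D(\nu_t\|\mu_G)-D(\nu_t\|\mu_G^K)$ does not depend on $t$. Hence $D(\nu_t\|\mu_G)$ is non-increasing, and the bound also holds at time $K^2$.
\end{proof}

\begin{Lemma}\label{lem:local}
Fix $K$. The quantity $\frac{1}{v(G)}\sum_{e\in E(G)}\E_{\nu_G^K}X_e$ converges along every Benjamini--Schramm convergent sequence of maximum degree at most $\Delta$.
\end{Lemma}

\begin{proof}
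If $e$ lies inside a block $S$, then $X_e(\pi)=(1-y)c_{G[S]/e}/c_{G[S]}$. Otherwise $X_e(\pi)=0$. So for a vertex $o$ the number $\phi_o=\frac12\sum_{e\ni o}X_e\in[0,\Delta]$ depends only on the rooted graph $(G[S_o],o)$. The quantity in question is the average of $\E\phi_o$ over the vertices $o$.

An update at $v$ reads and changes only the sets $S_u$ with $u\in\Lambda_v$, by a rule that depends only on $G[\Lambda_v]$. Call a sequence of updates at vertices $v_1,\dots,v_\ell$ a \emph{chain} if their times decrease and lie in $[0,K^2]$, $o\in\Lambda_{v_1}$, and $\Lambda_{v_i}\cap\Lambda_{v_{i+1}}\neq\emptyset$ for all $i$. Only the updates that occur in chains can affect the final value of $S_o$. Let $N$ be an upper bound for the size of a ball of radius $4K$. The expected number of chains of length $\ell$ is at most $(NK^2)^\ell/\ell!$. If there is no such chain, then $S_o$ is unchanged when we switch off all clocks at distance more than $4K\ell$ from $o$. Thus $\E\phi_o$ differs by at most $\Delta(NK^2)^\ell/\ell!$ from a bounded function of the ball of radius $4K(\ell+1)$ around $o$. The average of such a function converges, and the error tends to $0$ as $\ell\to\infty$.
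\end{proof}

\begin{Th}\label{th:bounded}
Let $(G_n)_n$ be a Benjamini--Schramm convergent sequence of bounded degree. Then $\frac{1}{v(G_n)}\ln Z_{G_n}$ converges for all $\lambda>0$, $h\geq 0$ and $s>0$.
\end{Th}

\begin{proof}
First let $h>0$. Lemmas~\ref{lem:transport} and~\ref{lem:mix} and the Cauchy--Schwarz inequality give
$$\frac{1}{v(G)}\Big|\sum_ep_e-\sum_e\E_{\nu_G^K}X_e\Big|\leq\frac{C}{\sqrt K}.$$
Since $K$ is arbitrary, Lemma~\ref{lem:local} shows that
$$\frac{1}{v(G)}\frac{d}{ds}\ln Z_G=\frac{\theta}{v(G)}\sum_ep_e$$
converges along $(G_n)_n$, for every $s>0$. By Lemma~\ref{lem:edge} we have $\theta p_e=yZ_{G/e}/Z_G\leq 1/\lambda$, so this derivative lies in $[0,\Delta/\lambda]$. At $s=0$ we have $Z_G=(\lambda+h)^{v(G)}$. Integrating in $s$, we get the claim by dominated convergence.

For $h=0$, note that $\lambda\leq\lambda+h|S|\leq\lambda\exp(h|S|/\lambda)$. So replacing $0$ by $h$ changes $\frac{1}{v(G)}\ln Z_G$ by at most $h/\lambda$, and we can let $h\to 0$.
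\end{proof}

Since $k(G_n)/v(G_n)$ converges, \eqref{eq:ZT} now gives the convergence in Theorem~\ref{th:main} for sequences of bounded degree, $x>1$ and $0<y<1$.

\section{Proof of Theorems~\ref{th:main} and~\ref{th:acyclic} in general}\label{sec:general}

In this section $h=0$, and all graphs have average degree at most $\overline d$.

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:acyclic}]
We first remove the degree bound, keeping $x>1$ and $0<y<1$. Let $G^\Delta$ be obtained from $G$ by deleting every edge that has an end of degree greater than $\Delta$. Let $V'$ be the set of ends of the deleted edges, and let $\beta=|V'|/v(G)$. By Lemma~\ref{lem:rec},
$$Z_G=\sum_F\lambda^{v(G)-|F|}(1-y)^{|F|}y^{\act(F)}.$$
Split each forest $F$ into a forest $F_0$ of $G^\Delta$ and a forest $F'$ of deleted edges. An edge of $G^\Delta$ that is active for $F_0$ is also active for $F$. Every forest $F'$ can be oriented so that all out-degrees are at most $1$. Writing $d_v$ for the degree in $G$, we get
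$$1\leq\frac{Z_G}{Z_{G^\Delta}}\leq\sum_{F'}\lambda^{-|F'|}\leq\prod_{v\in V'}\Big(1+\frac{d_v}{\lambda}\Big)\leq\Big(1+\frac{\overline d}{\lambda\beta}\Big)^{\beta v(G)}.$$
The first inequality holds by Lemma~\ref{lem:rec}(a), and the right side is $1$ if $\beta=0$. If $(G_n)_n$ is convergent, then so is $(G_n^\Delta)_n$. The numbers $\beta$ converge too, and their limit tends to $0$ as $\Delta\to\infty$. So Theorem~\ref{th:bounded} implies that $\frac{1}{v(G_n)}\ln Z_{G_n}$ converges. By \eqref{eq:ZT}, so does $\frac{1}{v(G_n)}\ln T_{G_n}(x,y)$.

Next we pass to the boundary of the half-strip. The polynomial $T_G$ has non-negative coefficients, and its degrees in $x$ and $y$ are at most $v(G)$ and $e(G)$. Hence for $1\leq x\leq x'$ and $0<y\leq y'$,
\begin{equation}\label{eq:cont1}
T_G(x,y)\leq T_G(x',y')\leq(x'/x)^{v(G)}(y'/y)^{e(G)}T_G(x,y).
\end{equation}
Near the line $y=0$ we claim that
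\begin{equation}\label{eq:cont2}
T_G(x,0)\leq T_G(x,y)\leq(1-y)^{-v(G)}T_G(x,0)\qquad(x\geq 1,\ 0<y<1).
\end{equation}
It is enough to prove the second inequality for $x>1$. Put $\lambda=(x-1)(1-y)$. Since $G$ has no loops, $Z_G$ is increasing in $s$, and as $s\to\infty$ with $\lambda$ fixed it tends to $\lambda^{k(G)}T_G(1+\lambda,0)$. As $\lambda\leq x-1$, we obtain
$$(x-1)^{k(G)}(1-y)^{v(G)}T_G(x,y)\leq\lambda^{k(G)}T_G(1+\lambda,0)\leq(x-1)^{k(G)}T_G(x,0),$$
which proves \eqref{eq:cont2}.

By \eqref{eq:cont1} and \eqref{eq:cont2}, the functions $\frac{1}{v(G_n)}\ln T_{G_n}$ are finite and equicontinuous at every point of $[1,\infty)\times[0,1]$. They converge on a dense subset, so they converge everywhere to a continuous function. Two sequences with the same Benjamini--Schramm limit can be merged into one convergent sequence, so they give the same function. This proves Theorem~\ref{th:main}, and Theorem~\ref{th:acyclic} follows by \eqref{eq:chrom}.
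\end{proof}

\end{document}
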